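\documentclass[runningheads]{llncs}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[breaklinks,bookmarks=false]{hyperref}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\tin}{in}
\DeclareMathOperator{\tout}{out}
\DeclareMathOperator{\hit}{hit}
\DeclareMathOperator{\Var}{Var}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}

\begin{document}

\title{Tight bounds for dynamic dispatching of binary methods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Dynamic dispatching of binary methods}
\institute{}

\maketitle

\begin{abstract}
In binary dispatching we are given a hierarchy of $n$ classes and $m$ methods with two arguments each, and for every call we must find the most specific applicable method. If the methods never change, linear space allows $\Oh(\frac{\log m}{\log\log m})$ query time, which is optimal~\cite{Gawrychowski}. The dynamic case was left open.

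We give a deterministic linear space structure which inserts and deletes methods in $\Oh(\log^{2+\epsilon}n)$ time and answers queries in $\Oh((\frac{\log n}{\log\log n})^2)$ time. Our main result is that the square is necessary. With $w$-bit cells and update time $t_u$, a query needs $\Omega((\frac{\log n}{\log(wt_u)})^2)$ cell probes, even if amortization and bounded error are allowed. The same bound follows for dynamic two-dimensional range parity. This settles a question of \Patrascu, for which the best known bound was $\widetilde\Omega(\log^{3/2}n)$.
\end{abstract}

\section{Introduction}

In an object-oriented language with multi-methods, the implementation executed by a call depends on the run-time classes of all its arguments. The $n$ classes form a tree. Each of the $m$ implementations names one class per argument, and applies whenever the actual classes descend from the named ones. Dispatching is the task of selecting the most specific implementation that applies. We study methods with two arguments when implementations can be added and removed between calls, as happens when code is loaded at run time.

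The static problem is well understood. Ferragina \emph{et al.}~\cite{Ferragina} reduced it to searching among rectangles, and Alstrup \emph{et al.}~\cite{Alstrup} obtained logarithmic query time in linear space. Gawrychowski~\cite{Gawrychowski} reached $\Oh(\frac{\log m}{\log\log m})$ query time after linear preprocessing, matching a lower bound of \Patrascu~\cite{Unifying}, and asked for a dynamic structure. Chan \emph{et al.}~\cite{Chan} later obtained optimal query time in linear space for arbitrary static rectangles with priorities. With updates, one can use the stabbing-max structure of Nekrich~\cite{Nekrich}. It takes $\Oh(\frac{m\log m}{\log\log m})$ space, $\Oh(\frac{\log^2m}{\log\log m})$ amortized time per update and $\Oh((\frac{\log m}{\log\log m})^2)$ time per query. The best lower bound we know of for polylogarithmic update time is $\Omega(\frac{\log n}{\log\log n})$, and it holds already for a single argument~\cite{Marked}.

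This gap reflects a general difficulty. Larsen~\cite{Larsen} proved an $\Omega((\frac{\log n}{\log\log n})^2)$ bound for weighted range counting by combining the chronogram method~\cite{FredmanSaks} with cell sampling~\cite{PTW}. His argument needs every answer to reveal $\Omega(\log n)$ bits about each epoch of updates, which is far from true for dispatching. Larsen, Weinstein and Yu~\cite{LWY} handled one-bit answers, and proved $\widetilde\Omega(\log^{3/2}n)$ for the parity versions of range counting and rectangle stabbing. Recently Ko~\cite{Ko1,Ko2,Ko3} reached $\Omega((\frac{\log n}{\log\log n})^2)$ for Boolean multiphase problems, in which a query refers to a large preprocessed random set. As he points out~\cite{Ko1}, this leaves open \Patrascu's question~\cite{Counting,Thorup} of whether two-dimensional range parity needs $\widetilde\Omega(\log^2n)$ time.

We start in Section~\ref{section:algorithm} with a dynamic structure of linear size which answers queries in $\Oh((\frac{\log n}{\log\log n})^2)$ time and performs updates in $\Oh(\log^{2+\epsilon}n)$ time, both in the worst case. Section~\ref{section:tradeoff} recalls how slower updates give faster queries. The rest of the paper is devoted to the main result. In Section~\ref{section:sampling} we develop a form of cell sampling in which the decoder can tell which queries his sample resolves. In Section~\ref{section:lower bound} we use it to prove that update time $t_u$ forces query time $\Omega((\frac{\log n}{\log(wt_u)})^2)$, where $w$ is the cell size. Hence for $w=\Theta(\log n)$ and every $\log^{2+\epsilon}n\leq t_u\leq n$ the optimal query time is
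$$\Theta\left(\left(\frac{\log n}{\log t_u}\right)^2\right).$$

The lower bound holds even if the query only has to distinguish no applicable method from exactly one. For this reason it also applies to rectangle stabbing emptiness, range parity and unweighted range counting.

\section{Preliminaries}

We use the terminology of~\cite{Gawrychowski}. A rooted tree $T$ on $n$ vertices is fixed, and every vertex counts as its own ancestor. A \emph{bridge} is a pair of vertices $(u,v)$. It \emph{applies} to $(u',v')$ if $u$ is an ancestor of $u'$ and $v$ is an ancestor of $v'$. An applicable bridge $(u,v)$ is the \emph{lowest} if all applicable bridges apply to $(u,v)$. In \emph{dynamic dispatching} we maintain an initially empty set of at most $m$ bridges under insertions and deletions. A query $(u',v')$ returns the lowest applicable bridge, or reports that no bridge applies, or reports ambiguity.

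Consider the two applicable bridges which lexicographically maximize the pairs $(\depth(v),\depth(u))$ and $(\depth(u),\depth(v))$. The lowest bridge exists exactly when they coincide, and then it equals both. So, as in~\cite{Gawrychowski}, it suffices by symmetry to find the first of them, which we call the \emph{best} bridge.

Logarithms are binary. The upper bounds are for the word RAM with $\Theta(\log n)$-bit words, and use the following result.

\begin{lemma}[fusion nodes~\cite{FredmanWillard}]\label{lemma:fusion}
A set of $b=\Oh(\log^{1/6}n)$ integers, each fitting in a word, can be stored in $\Oh(b)$ words, in $\Oh(b^4)$ time, so that the rank of any integer can be found in constant time.
\end{lemma}

The lower bound is for the cell probe model. Cells and addresses have $w\geq\log n$ bits, and only memory accesses are counted. The structure may preprocess $T$ arbitrarily and read a random string for free. It has \emph{update time} $t_u\geq1$ if, for every $s$, the first $s$ updates of any sequence make at most $st_u$ probes in expectation. It has \emph{query time} $t_q$ if every query makes at most $t_q$ probes in expectation.

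We will repeatedly need one second moment calculation. Suppose that each of finitely many \emph{items} $I$ has a \emph{rate} $p(I)>0$, and put $\bar p(I)=\min(1,p(I))$. For a set $V$ of items, $p(V)$ and $\bar p(V)$ denote the products over $V$. A \emph{sample} contains each item independently with probability $\bar p(I)$. We put $Z(V)=1/\bar p(V)$ if all of $V$ is sampled and $Z(V)=0$ otherwise, so that $\E Z(V)=1$. Let $\nu$ be a measure of total mass $|\nu|$ on a finite set, each element $q$ of which holds a set $A(q)$ of items. We write $\nu[V]$ for the mass of $\{q:V\subseteq A(q)\}$, abbreviate $\nu[\{I\}]$ to $\nu[I]$, and write $\nu_F$ for the restriction of $\nu$ to $F$, without normalization.

\begin{lemma}\label{lemma:moment}
Assume that $|A(q)|\leq r\leq K$ for all $q$, and $\nu[V]\leq\theta K^{-|V|}p(V)$ for all nonempty $V$. Then $\hat\nu=\sum_q\nu(q)Z(A(q))$ has mean $|\nu|$ and variance at most $2r\theta|\nu|/K$. In particular, if $|\nu|\geq\theta$ then $\Pr[\hat\nu<|\nu|/2]\leq8r/K$.
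\end{lemma}

\begin{proof}
For sets of items $A,A'$ we have
$$\E[Z(A)Z(A')]=\frac1{\bar p(A\cap A')}\leq\prod_{I\in A\cap A'}\Big(1+\frac1{p(I)}\Big)=\sum_{V\subseteq A\cap A'}\frac1{p(V)}.$$
The terms with $V=\emptyset$ add up to the squared mean, so
$$\Var\hat\nu\leq\sum_q\nu(q)\sum_{\emptyset\neq V\subseteq A(q)}\frac{\nu[V]}{p(V)}\leq\theta|\nu|\big((1+1/K)^r-1\big)\leq\frac{2r\theta|\nu|}K.$$
The last claim follows from Chebyshev's inequality.
\qed
\end{proof}

\section{Dynamic algorithm}
\label{section:algorithm}

Fix $0<\epsilon\leq\frac12$, and let $B=\max(2,\lfloor\log^{\epsilon/5}n\rfloor)$ and $h=\lceil\frac{\log n}{\log\log n}\rceil$. We will keep every bridge on $\Oh(h)$ levels of a tree of degree $B$, using only $\Oh(\log\log n)$ bits per level, as is done in~\cite{HeMunro,Nekrich}. A bridge will be a pair of parentheses, so that priorities are expressed by nesting and need not be stored. The sequences of parentheses are handled by a variant of the range min-max tree of Navarro and Sadakane~\cite{NavarroSadakane}.

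Fix an alphabet of size $\Oh(B^2)$ and a family of $\Oh(B)$ functions from this alphabet to $\{-1,0,1\}$. For a function $g$ of the family and a sequence, let $g[i]$ be the sum of $g$ over the first $i$ symbols.

\begin{lemma}\label{lemma:sequence}
After $\Oh(n)$ preprocessing shared by all sequences, a sequence of length $\ell\leq n^{\Oh(1)}$ can be kept in $\Oh(1+\ell/h)$ words so that inserting or deleting a symbol at a given position takes $\Oh(hB^5)$ time, and each of the following takes $\Oh(h)$ time:
\begin{enumerate}
\item given $g$ and $i$, compute $g[i]$,
\item given a nonnegative $g$ and a value $a$, find the smallest $i$ with $g[i]=a$,
\item given $g$ and $i$, find the largest $0\leq j<i$ with $g[j]<g[i]$, if there is one.
\end{enumerate}
\end{lemma}

\begin{proof}
Add the constant function $1$ to the family, so that positions are prefix sums too. Cut the sequence into blocks of $h^2$ to $2h^2$ symbols, allowing a sole block to be shorter. A block is a linked list of $\Oh(h)$ words. Each word except the last packs $\Theta(h)$ symbols into at most $\frac12\log n$ bits. Shared tables of size $o(n)$ give sums, minimum prefix sums and results of searches within one word, so a block can be scanned in $\Oh(h)$ time.

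The blocks are the leaves of a $(B,2B)$-tree of height $\Oh(h)$. For every $g$ and every child, a node stores the prefix sum just before the child and the minimum prefix sum inside the child, both relative to the beginning of the node. These two collections are kept in fusion nodes. For each rank in the first we store the corresponding child. For each rank in the second we store a bit mask of the children with a smaller minimum. A node takes $\Oh(B^2)=\Oh(h)$ words, which gives the space bound.

The first two operations descend once, in constant time per node, and scan one block. For the third we compute $g[i]$ and scan the block of $i$ to the left of $i$. If this fails, we climb until some child to the left of the path has minimum below $g[i]$, and then descend, always into the last such child. Each step takes constant time using the masks. The value $j=0$ is checked last. An update changes $\Oh(1)$ blocks, which are rescanned in $\Oh(hB)$ time, and $\Oh(1)$ nodes per level, each rebuilt in $\Oh(B^5)$ time by Lemma~\ref{lemma:fusion}.
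\qed
\end{proof}

\begin{theorem}\label{theorem:linear}
After $\Oh(n)$ preprocessing, dynamic dispatching can be solved deterministically in $\Oh(n+m)$ space, with worst-case update time $\Oh(\log^{2+\epsilon}n)$ and worst-case query time $\Oh((\frac{\log n}{\log\log n})^2)$.
\end{theorem}

\begin{proof}
Let $\tin(v),\tout(v)\in[0,2n)$ be the times at which a depth-first traversal enters and leaves $v$. A bridge $(u,v)$ gives an opening parenthesis with key $(\tin(v),\tin(u))$ and a closing one with key $(\tout(v),-\tin(u))$. In the lexicographic order of keys these pairs are properly nested. We keep them in a balanced search tree with subtree sizes, which converts between keys and positions in $\Oh(\log n)$ time.

The \emph{endpoints} of $(u,v)$ are $2\tin(u)$ and $2\tout(u)$. Build a base tree of degree $B$ and height $\Oh(h)$ on the leaves $0,\ldots,4n-1$. Every inner node $z$ stores, using Lemma~\ref{lemma:sequence} and in the order of keys, the parentheses of all bridges with an endpoint below $z$. A symbol tells whether the parenthesis is opening and, for each of the two endpoints, whether it lies to the left of $z$, to the right of $z$, or below which child. For each child $f$ we define two functions. The function $g_f$ is $1$ if an endpoint is below $f$, and $0$ otherwise. We say that a bridge \emph{spans} $f$ if one endpoint is to the left of $f$ and the other to the right. The function $e_f$ is $+1$ and $-1$ on the opening and closing parentheses of such bridges, and $0$ elsewhere.

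The first two operations of Lemma~\ref{lemma:sequence}, applied to $g_f$, translate positions from $z$ to $f$ and back. A bridge is stored in at most two nodes per level. Hence an update takes $\Oh(h^2B^5)=\Oh(\log^{2+\epsilon}n)$ time, and all the sequences take $\Oh(n+m)$ words.

For a query $(u',v')$ let $x=2\tin(u')+1$, and cut the sequence after the last key whose first component is at most $\tin(v')$. A bridge applies exactly when $x$ lies between its endpoints and the cut lies between its parentheses. The best bridge is the applicable one which opens last. Since $x$ is not an endpoint, it lies between the endpoints of a bridge if and only if some node on the path to $x$ stores the bridge and the bridge spans the next node of the path. (Take the deepest node of the path with an endpoint below it.)

We descend to $x$, translating the position $i$ of the cut. At a node whose successor on the path is $f$, the third operation applied to $e_f$ and $i$ returns some $j$, or nothing. In the first case, position $j+1$ holds the last opening parenthesis of a bridge which spans $f$ and is still open at the cut. In the second there is no such bridge in this node. We then walk back up, translating the best position found so far and comparing it with the one found at the current node. At the root we convert the position into a bridge. This takes $\Oh(h^2+\log n)=\Oh(h^2)$ time.
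\qed
\end{proof}

\section{Trading update time for query time}
\label{section:tradeoff}

For larger update times a standard product of two segment trees is enough. We include it to show that the lower bound is tight over the whole range.

\begin{theorem}\label{theorem:tradeoff}
For every $\log^4n\leq t\leq n$, dynamic dispatching can be solved deterministically in polynomial space, with worst-case update time $\Oh(t)$ and worst-case query time $\Oh((\frac{\log n}{\log t})^2)$.
\end{theorem}

\begin{proof}
Build a tree of degree $b=\lceil t^{1/8}\rceil$ and height $H=\Oh(\frac{\log n}{\log t})$ on $[0,2n)$. Every interval $[\tin(u),\tout(u))$ is a disjoint union of the ranges of $\Oh(bH)$ nodes, so a bridge is represented by $\Oh(b^2H^2)$ pairs of nodes. A table stores, for every pair of nodes, a balanced search tree of its bridges ordered by $(\depth(v),\depth(u))$, together with the maximum. An update takes $\Oh(b^2H^2\log n)=\Oh(t)$ time. A query compares the maxima of the $\Oh(H^2)$ pairs formed by an ancestor of $\tin(u')$ and an ancestor of $\tin(v')$.
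\qed
\end{proof}

\section{Sampling a modified memory}
\label{section:sampling}

This section concerns an arbitrary deterministic query algorithm which makes at most $r\geq1$ probes, whatever values it reads. Let $\mu$ be the uniform distribution on a finite set $Q$ of queries. A \emph{receiver} knows the algorithm, a memory state $M_0$ and a set of addresses $C$. A \emph{sender} also knows the true memory $M$. It differs from $M_0$ on a set of addresses $W$ with $|W|\leq S$ and $W\cap C=\emptyset$. This is essentially the model with pre-initialized memory and a cache of Larsen and Yu~\cite{LarsenYu}. We assume that
$$K\text{ is a power of two},\qquad K\geq1000r^2w,\qquad K^2\leq S\leq2^w,$$
and put $\Lambda=S/K^9$. The sender may transmit only about $S/K$ bits.

If she sends a random subset of $W$, the receiver cannot distinguish a modified cell outside the sample from an unmodified cell, so he does not know which of his simulations are correct. This is the obstacle described in~\cite{LWY}. We remove it one probe at a time. If the receiver can replay a weighted sample of the queries up to some probe, he can estimate how often each address is probed next. Addresses that are rarely probed may be assumed to be unmodified, because $W$ is small. The estimate for a frequently probed cell is unreliable only if the queries probing it depend on a few of the objects that we sample. If they depend on a single object, we attach the cell to it. If they depend on a combination of objects, we replace the combination by a single object beforehand.

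\paragraph{Items.}
The sender simulates all queries together in $R=2r+1$ rounds. At the start of round $s$ a query $q$ holds a set of items $A_s(q)$, with $A_1(q)=\emptyset$. Its simulated execution has either halted or is about to probe an address $c_s(q)$. An item $I$ has a \emph{stamp}, which is the round of its creation, a rate $p(I)$ and a \emph{capacity} $\kappa(I)$. Its \emph{core} is a string containing these three numbers and some data specified below. In every later round $s$ it acquires a list $\mathcal L_s(I)$ of cells. Its \emph{record} consists of the core and the lists acquired so far. We write $\mu(I)$ for the mass of the queries which receive $I$ when it is created. No query receives it later, and a query receives at most one item per round.

For $\tau\geq0$ we also consider the \emph{$\tau$-run} of $q$. This is a variant of its simulation, defined below, whose state at the start of round $s$ is denoted by $A_s^\tau(q)$ and $c_s^\tau(q)$.

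\paragraph{Rounds.}
Round $s$ consists of four steps.
\begin{enumerate}
\item The sender appends to her message $\Phi$ two independent samples of the existing items. The first has rates $p(I)$ and lists records. The second has rates $K^6p(I)$ and lists only cores. Let $Z_s$ be the function $Z$ of the first sample. Define $Z_s^\tau$ in the same way, but using the second sample and its rates for the items with stamp $\tau$.

\item A set $U$ of at least two existing items is declared \emph{heavy} in this round if
\begin{equation}\label{eq:heavy}
\sum_{q:\,U\subseteq A_s(q)}\mu(q)\,Z_s(A_s(q)\setminus U)\geq\frac{p(U)}{2K^{3|U|}S}.
\end{equation}
The set $D_s$ consists of the addresses $c$ such that, for some $0\leq\tau<s$,
\begin{equation}\label{eq:discovered}
\sum_{q:\,c_s^\tau(q)=c}\mu(q)\,Z_s^\tau(A_s^\tau(q))\geq\frac1{2K^2S}.
\end{equation}

\item For every existing item $I$, the list $\mathcal L_s(I)$ consists of the pairs $(c,M[c])$ with $c\in W$ and
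\begin{equation}\label{eq:list}
\mu\{q:I\in A_s(q),\ c_s(q)=c\}\geq\frac{\mu(I)}{K^6\kappa(I)}.
\end{equation}
It has at most $K^6\kappa(I)$ entries.

\item Every query which has not retired makes the first possible move among the following, where $c=c_s(q)$.
\begin{enumerate}
\item If $A_s(q)$ has a heavy subset, take the first one $U$ in a fixed order on sets of stamps, and \emph{merge} it: replace its items by the \emph{bundle} containing $U$.
\item If the execution has halted, \emph{retire}. The items held never change again.
\item If $c\in D_s\setminus C$, read $M[c]$ and receive the \emph{atom} of $c$.
\item If $c$ occurs in $\mathcal L_s(I)$ for some $I\in A_s(q)$, read $M[c]$ and replace the oldest such $I$ by its \emph{upgrade}.
\item Read $M_0[c]$.
\end{enumerate}
\end{enumerate}

The $\tau$-run makes its moves by the same rule, using the heavy sets, the sets $D_s$, the lists and the items of the ordinary simulation. The only difference is that the item with stamp $\tau$ is \emph{frozen}: the run ignores its lists and all heavy sets containing it. A $\tau$-run creates no items. If it asks for an item which the ordinary simulation has not created in that round, it is abandoned and is left out of all later sums~\eqref{eq:discovered}. The $0$-run is the ordinary simulation. The states at the start of round $s$ depend only on earlier rounds, so the definition is not circular.

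\paragraph{New items.}
Round $s$ creates exactly the items requested in step 4. Each gets a capacity and a base rate $p_0\leq1$. Its rate $p(I)$ is then
\begin{equation}\label{eq:rate}
\max\big(p_0(I),\ \Lambda\mu(I)/\kappa(I)\big),\quad\text{rounded up to a power of two}.
\end{equation}

The core of the atom of $c$ contains $(c,M[c])$. Its capacity is $K$ and its base rate is $K^{-13}$.

The core of the upgrade of $I$ contains the current record of $I$. Its capacity is $K^8\kappa(I)$ and its base rate is $\bar p(I)/K^9$.

To define the bundles, consider the distinct sets $U$ merged in this round. The \emph{leader} of $U$ is its oldest item of maximum capacity. Let $\kappa'$ be the maximum capacity of the other items of $U$, and let $\omega(U)=\bar p(U)K^{-4|U|}$. Take all merged sets with the same leader $I$ and the same $\kappa'$. Sort them by decreasing $\omega$ and cut them into consecutive groups of $\kappa(I)/\kappa'$ sets, the last group possibly smaller. Each group becomes one bundle of capacity $K^8\kappa(I)$. Its core contains the current record of $I$, once, and for each set of the group the current records of its other items. The first bundle has base rate $\bar p(I)/K^9$. Every further bundle has base rate $\omega(U^*)/(K^{17}\kappa')$, where $U^*$ is its first set.

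\medskip
A query reads at most $r$ cells, so it holds at most $r$ items and merges at most $r$ times. Hence it retires within $R$ rounds. Let $A(q)=A_{R+1}(q)$, let $a(q)$ be the output of its simulated execution, and let $D=\bigcup_sD_s$. We first check that the receiver can follow the construction.

\begin{lemma}\label{lemma:replay}
Let $0\leq\tau<s\leq R+1$. Suppose that the receiver has $\Phi$ and, for a set $J$ of items, their records from the start of round $s$, except that for the items with stamp $\tau$ he has only the cores. Then he can find all $q$ whose $\tau$-run reaches round $s$ with $A_s^\tau(q)\subseteq J$, and reproduce these runs up to that point.
\end{lemma}

\begin{proof}
We use induction on $s$. Let $s'<s$. The claim for $s'$, applied to the samples of round $s'$, lets the receiver find all nonzero terms of~\eqref{eq:discovered}, so he knows $D_{s'}$. Applied with $\tau=0$ to the first sample together with $U$, it lets him evaluate~\eqref{eq:heavy} in round $s'$ for any set $U$ whose records from the start of that round he has.

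He now unpacks the given cores recursively and replays the $\tau$-run of every $q$ from round $1$. To determine a move he needs only the records of the items held, including the lists of the current round, and he does not need the lists of the frozen item. He recognizes the core of the new item by its stamp and by the address, the item or the set that it contains. He gives up on $q$ if a needed list or core is missing. Every move that he makes is correct.

Each item ever held by the run either belongs to $A_s^\tau(q)$ or has been replaced, and then its record up to that round is contained in the core of its replacement. So nothing is missing if $A_s^\tau(q)\subseteq J$.
\qed
\end{proof}

Next we bound the price of sampling all the items of a query. Put
$$\psi(I)=K^{33}\kappa(I)/\bar p(I).$$
The point of the bundles is that merging does not increase the product of these numbers.

\begin{lemma}\label{lemma:potential}
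If a query has made $e$ moves of types (c) and (d), then the product of $\psi(I)$ over the items that it holds is at most $K^{47e}$.
\end{lemma}

\begin{proof}
An atom has $\psi\leq K^{33}\cdot K\cdot K^{13}=K^{47}$, and an upgrade multiplies $\psi$ by at most $K^{17}$. Suppose that a set $U$ with leader $I$ and $|U|=\ell\geq2$ is merged. Whether or not its bundle is the first one, the base rate of the bundle is at least $\omega(U)/(K^{17}\kappa')$. So the bundle has
$$\psi\leq K^{33}\cdot K^8\kappa(I)\cdot\frac{K^{17+4\ell}\kappa'}{\bar p(U)}\leq\frac{K^{33\ell}\kappa(I)\kappa'}{\bar p(U)}\leq\prod_{I'\in U}\psi(I'),$$
because $58+4\ell\leq33\ell$.
\qed
\end{proof}

\begin{lemma}\label{lemma:size}
We have $\E|D|\leq K^3S$ and $\E\sum_Ip(I)\kappa(I)\leq24r\Lambda$, where the sum is over all items ever created. The message $\Phi$, followed by the final records of one more sample with rates $p(I)$, has a prefix-free encoding of expected length at most $S/K$.
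\end{lemma}

\begin{proof}
For fixed $s$ and $\tau$, the left side of~\eqref{eq:discovered} summed over all $c$ has expectation at most $1$. Hence $\E|D|\leq2R^2K^2S\leq K^3S$.

We show by induction on $s$ that the items with stamp $s$ satisfy $\E\sum p\kappa\leq8\Lambda$. Since $R\leq3r$, this gives the second claim. These items have $\sum\mu(I)\leq1$, so by~\eqref{eq:rate} it suffices to prove $\E\sum p_0\kappa\leq3\Lambda$. We split this sum into three parts.

The atoms contribute at most $K^{-12}\E|D|\leq\Lambda$.

Capacities take at most $R$ values. So an older item $I$ has at most one upgrade and leads at most $R$ first bundles in this round, each with $p_0\kappa\leq p(I)\kappa(I)/K$. By induction they contribute at most $(R+1)\cdot8R\Lambda/K\leq\Lambda$.

Any other bundle has $p_0\kappa=K^{-9}\omega(U^*)\kappa(I)/\kappa'$. This is at most $K^{-9}$ times the sum of $\omega$ over the preceding group, which is full. A merged set $U$ is heavy, so $\omega(U)$ is at most $2SK^{-|U|}$ times the left side of~\eqref{eq:heavy}. Given the earlier rounds, that side has expectation $\mu\{q:U\subseteq A_s(q)\}$. As $\sum_{\emptyset\neq U\subseteq A_s(q)}K^{-|U|}\leq2r/K$ for every $q$, these bundles contribute at most $K^{-9}\cdot4rS/K\leq\Lambda$. This completes the induction.

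We now claim that, counting delimiters, a core fits in $\kappa(I)$ bits and a record in $K^7\kappa(I)$ bits. Every item is held by some query, so Lemma~\ref{lemma:potential} and~\eqref{eq:rate} give $\kappa(I)\leq K^{47r}$ and $K^{-47r}\leq p(I)\leq2^{w+1}$. Both are powers of two, so they fit, together with the stamp and the type of the item, in a header of $K/2$ bits. The claim follows by induction on the stamp. An atom adds $2w$ bits to the header. An upgrade of $I$ adds one record, of at most $K^7\kappa(I)$ bits. A bundle with leader $I$ adds this record and at most $r\kappa(I)/\kappa'$ records of at most $K^7\kappa'$ bits each, so at most $(r+1)K^7\kappa(I)$ bits in total, which leaves ample room for separators. Finally, a record adds to the core at most $R$ lists of at most $(2w+2)K^6\kappa(I)$ bits each.

Thus the two samples of a round take at most $2+2K^7\cdot24r\Lambda\leq50rS/K^2$ bits in expectation, and so does the last sample. The total is at most $200r^2S/K^2\leq S/K$.
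\qed
\end{proof}

It remains to show that move (e) rarely reads a wrong value. Fix a round $s$ and the outcome of all earlier rounds. Until the end of the next proof, the notation $\nu[V]$ refers to the sets $A_s(q)$. We define a set $Q_s\subseteq Q$ by the greedy extraction of spread families known from the sunflower literature~\cite{ALWZ,Kupavskii}. Start with $F=Q$. Among the sets $U$ of at least two items, choose one maximizing $\mu_F[U]K^{3|U|}/p(U)$. If the maximum is at least $1/S$, remove from $F$ the set $F_U=\{q\in F:U\subseteq A_s(q)\}$ and repeat. Let $Q_s$ be the final $F$. Then
\begin{equation}\label{eq:light}
\mu_{Q_s}[V]\leq K^{-3|V|}p(V)/S\qquad\text{whenever }|V|\geq2.
\end{equation}
We say that a query \emph{fails} in round $s$ if it makes one of the moves (b)--(e), and it either lies outside $Q_s$ or reads a value different from the one in $M$.

\begin{lemma}\label{lemma:error}
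The expected mass of the queries failing in round $s$ is at most $17r/K$.
\end{lemma}

\begin{proof}
All probabilities are over the samples of round $s$. The set $Q_s$, the lists $\mathcal L_s(I)$ and the states of all runs at the start of the round do not depend on them.

Consider a removed set $F_U$. By the maximality of $U$, every set $V$ disjoint from $U$ satisfies $\mu_{F_U}[V]\leq\mu(F_U)K^{-3|V|}p(V)$. Apply Lemma~\ref{lemma:moment} to $\mu_{F_U}$ and the sets $A_s(q)\setminus U$, with $\theta=\mu(F_U)$. With probability at least $1-8r/K$, the left side of~\eqref{eq:heavy} is at least $\mu(F_U)/2\geq p(U)/(2K^{3|U|}S)$. Then $U$ is heavy, and all queries of $F_U$ which have not retired make move (a). So the queries outside $Q_s$ contribute at most $8r/K$.

For $c\in W$, let $E_c$ be the set of $q\in Q_s$ such that $c_s(q)=c$ and $c$ occurs in none of the lists $\mathcal L_s(I)$ with $I\in A_s(q)$. These sets are disjoint. A query of $Q_s$ can fail only if it lies in some $E_c$ with $c\notin D_s$. The sets with $\mu(E_c)<\frac1{KS}$ have total mass at most $1/K$. It therefore suffices to prove that $\Pr[c\notin D_s]\leq8r/K$ whenever $\mu(E_c)\geq\frac1{KS}$.

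Let $\nu$ be $\mu_{E_c}$ scaled down to total mass $\frac1{KS}$. Call an item $I$ \emph{critical} if $\nu[I]>p(I)/(K^3S)$. For two distinct critical items, \eqref{eq:light} gives
$$\nu[\{I,I'\}]\leq\frac{p(I)p(I')}{K^6S}\leq S\,\nu[I]\,\nu[I'].$$
Since $\sum_I\nu[I]\leq r|\nu|$, the queries holding two or more critical items have $\nu$-mass at most $Sr^2|\nu|^2=r^2|\nu|/K\leq|\nu|/2$. Classify the other queries of $E_c$ by the stamp $\tau$ of their critical item, with $\tau=0$ if they have none. For some $\tau$ the restriction $\nu'$ of $\nu$ to this class has mass at least $|\nu|/(2R)\geq\theta$, where $\theta=\frac1{K^2S}$.

For a query in this class, the $\tau$-run agrees with the ordinary simulation until the start of round $s$. Indeed, if $\tau>0$ then the query still holds its item with stamp $\tau$. So no set containing this item has been selected in move (a), and the item has not been selected in move (d). Discarding options which were not selected changes no move.

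We verify the assumption of Lemma~\ref{lemma:moment} for $\nu'$, $\theta$ and the rates used in $Z_s^\tau$. These rates are at least the ordinary ones, so for $|V|\geq2$ it follows from~\eqref{eq:light}. Consider an item $I$ with $\nu'[I]>0$. If its stamp is not $\tau$ then it is not critical, so $\nu'[I]\leq\theta p(I)/K$. If its stamp is $\tau$, we use the fact that $c$ does not occur in $\mathcal L_s(I)$. By~\eqref{eq:list} and~\eqref{eq:rate},
$$\nu'[I]<\frac{\mu(I)}{K^6\kappa(I)}\leq\frac{p(I)}{K^6\Lambda}=\frac\theta K\cdot K^6p(I),$$
and $K^6p(I)$ is the rate of $I$ in $Z_s^\tau$. Hence, with probability at least $1-8r/K$, the left side of~\eqref{eq:discovered} is at least $|\nu'|/2\geq\theta/2$, which means that $c\in D_s$.
\qed
\end{proof}

We can now state the main lemma of this section. From here on, $\nu[V]$ refers to the final sets $A(q)$. Let $\hit(q)$ be the number of probes to $(D\cup W)\setminus C$ made by the true execution of $q$ on $M$.

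\begin{lemma}\label{lemma:main}
The construction has the following properties.
\begin{enumerate}
\item From $\Phi$ and the final records of any set $J$ of items, the receiver can find all $q$ with $A(q)\subseteq J$, and for each of them the values $a(q)$ and $\bar p(A(q))$.
\item Every item satisfies $\mu[I]\leq p(I)\kappa(I)/\Lambda$.
\item There is a set $G\subseteq Q$, determined by the construction, with $\E\mu(G)\geq1-51r^2/K$. For $q\in G$, the value $a(q)$ is the output of $q$ on $M$, and $\prod_{I\in A(q)}\psi(I)\leq K^{47\hit(q)}$.
\item This set satisfies $\mu_G[V]\leq K^{-|V|}p(V)/S$ whenever $|V|\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first property is Lemma~\ref{lemma:replay} with $s=R+1$ and $\tau=0$. The second follows from~\eqref{eq:rate}, as $\mu[I]\leq\mu(I)$. Let $G$ consist of the queries which never fail. Their simulated executions are the true ones, so the third property follows from Lemmas~\ref{lemma:potential} and~\ref{lemma:error}. A query of $G$ which retires in round $s$ lies in $Q_s$ and has $A(q)=A_s(q)$. Summing~\eqref{eq:light} over the $R\leq K$ rounds gives the last property.
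\qed
\end{proof}

\section{Lower bound}
\label{section:lower bound}

We require very little of the structure. A query outputs one bit. With probability at least $2/3$ it must be $0$ if no bridge applies, and $1$ if exactly one bridge applies. In the remaining cases it can be arbitrary. Let
$$k=\lceil40\log(wt_u)\rceil,\qquad K=2^k,\qquad L=\Big\lfloor\frac{\log n}{10k}\Big\rfloor,\qquad r=100w^2.$$
We want to prove that $t_q=\Omega((\frac{\log n}k)^2)$. We may assume that $L\geq800$, since otherwise the bound is a constant, and a correct query makes a probe with probability at least $1/3$. In particular $w\geq\log n\geq10^5$. We may also assume that $t_q\leq w^2$. If a query tries to make more than $r$ probes, we stop it and output $1$. This happens with probability at most $0.01$, and from now on we work with this truncated algorithm. Only one query will be asked, so we may assume that it does not write.

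We use one family of dyadic rectangles per epoch. These are the geometric form of the butterfly graphs of~\cite{Unifying,LWY}. Put $d_i=5ki$ and $N_i=2^{d_i}=K^{5i}$, so that $N_L\leq\sqrt n$. Let $T$ be the complete binary tree of depth $d_L$, padded with unused vertices, and let $Q$ be the set of pairs of its vertices of depth $d_L$. For $1\leq i\leq L$ and $1\leq j\leq d_i$, a \emph{candidate} of epoch $i$ and \emph{level} $j$ is a pair of its vertices of depths $j$ and $d_i-j$. We identify a candidate with the set of queries to which it applies. The $N_i$ candidates of one level partition $Q$ into sets of mass $1/N_i$. Candidates $y,y'$ of epoch $i$ and levels $j<j'$ satisfy
\begin{equation}\label{eq:cross}
\mu(y\cap y')\leq2^{j-j'}/N_i.
\end{equation}
Let $X_i$ contain each candidate of epoch $i$ independently with probability $\pi=w^{-3}$. There are fewer than $n$ candidates in total, and a query lies in $\sum_id_i\leq w^2$ of them.

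\begin{lemma}\label{lemma:updates}
There is a random sequence of updates, independent of the random string, which ends with the set of bridges $X_1\cup\dots\cup X_L$ for independent $X_1,\ldots,X_L$, and has the following property. For every $i$ there is a moment, with memory state $M_i$, such that $X_i$ is independent of the pair formed by $M_i$ and the random string, and at most $2w^2t_uN_i$ cells are written afterwards in expectation. If $t_u$ bounds the expected cost of every single update, then the sequence needs no deletions.
\end{lemma}

\begin{proof}
If $t_u$ bounds every single update, insert $X_L,\ldots,X_1$ in this order and take the moment just before $X_i$ is inserted. At most $w^2N_i$ insertions follow.

In general, let a $0$-block be empty. An $i$-block inserts a fresh copy of $X_i$, runs $K^5$ independent $(i-1)$-blocks, and deletes the copy. An $L$-block contains $N_L/N_i$ disjoint $i$-blocks and at most $\sum_i2d_iN_L\leq2w^2N_L$ updates. Hence a uniformly random one of its $i$-blocks makes at most $2w^2t_uN_i$ probes in expectation. Stop the $L$-block at a uniformly random $0$-block, and take the moment at which the enclosing $i$-block starts.
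\qed
\end{proof}

Let $M$ be the final memory. The chronogram method assigns a cell to the epoch which wrote it last. That would not work here, because a query with answer $0$ may read only cells that were never written. We assign cells by how often they are read instead. Given $M$ and the random string, the \emph{popularity} of an address is the average number of probes made to it by a query of $Q$. The popularities add up to at most $r$, and their sum has expectation at most $t_q$. For $1\leq i\leq L+1$ let $C_i$ be the set of the $N_i/K$ most popular addresses, with ties broken by address. Let $t_i$ be the expected total popularity of $C_{i+1}\setminus C_i$. Then $t_q\geq\sum_{i=1}^Lt_i$.

\begin{lemma}\label{lemma:epoch}
For every $1\leq i\leq L$ we have $t_i\geq\frac i{200}-1$.
\end{lemma}

\begin{proof}
Write $d=d_i$, $N=N_i$ and $X=X_i$, and suppose that $t_i+1<\frac i{200}=\frac d{1000k}$. We construct a short message which reveals too much about $X$.

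\paragraph{The message.}
The receiver knows $M_i$ and the random string. The sender first transmits the addresses $C=C_i$ and their contents in $M$. Let $M_0$ be $M_i$ with these contents substituted, let $W$ be the set of addresses where $M_0$ and $M$ differ, and put $S=N\sqrt K$. The parameters $K$, $r$ and $S$ satisfy the assumptions of Section~\ref{section:sampling}. One more bit tells whether $|W|\leq S$. If so, she runs the construction of that section, and sends $\Phi$ and the final records of a fresh sample with rates $p(I)$. Below, $Z$ refers to this last sample. If not, she stops. In that case we let there be no items, and put $G=\emptyset$, $a(q)=1$ and $\hit(q)=0$. By Lemma~\ref{lemma:size}, the expected length of the message is at most
\begin{equation}\label{eq:length}
2wN/K+1+N/\sqrt K\leq N/w^{10}.
\end{equation}

Choose independently a uniform query $q$ and a uniform level $j\in\{1,\ldots,d\}$, and let $y$ be the candidate of epoch $i$ and level $j$ containing $q$. Equivalently, $y$ is uniform among the $dN$ candidates of the epoch and $q$ is uniform in $y$. By Lemma~\ref{lemma:updates}, Markov's inequality and Lemma~\ref{lemma:main},
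\begin{equation}\label{eq:bad}
\Pr[q\notin G]\leq2w^2t_u/\sqrt K+51r^2/K\leq w^{-17}.
\end{equation}
An address outside $C_{i+1}$ has popularity at most $r/(K^4N)$, so by Lemma~\ref{lemma:size}
\begin{equation}\label{eq:hit}
\E\hit(q)\leq t_i+(K^3S+S)\frac r{K^4N}\leq t_i+1<\frac d{1000k}.
\end{equation}
By the first property of Lemma~\ref{lemma:main}, the receiver can compute for every candidate the number
$$\alpha(y)=\min\Big(1,\ N\sum_{q'\in y,\ a(q')=0}\mu(q')Z(A(q'))\Big).$$
We will show that it is typically large, but not when $y\in X$.

\paragraph{An item matters on few levels.}
Say that an item $I$ \emph{dominates} a candidate $y$ if $\mu_y[I]>p(I)/(KN)$. By the second property of Lemma~\ref{lemma:main}, $I$ dominates at most $KN\kappa(I)/\Lambda\leq K^{10}\kappa(I)$ candidates of each level. Call a query \emph{exceptional} if, for some item $I$, it lies in two candidates dominated by $I$ whose levels differ by at least $\log\psi(I)$. By~\eqref{eq:cross}, summing over the lower level and the difference, the exceptional queries have mass at most
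$$\sum_I2d\cdot\frac{(K^{10}\kappa(I))^2}{N\psi(I)}\leq\frac{2d}{K^{13}N}\sum_Ip(I)\kappa(I).$$
By Lemma~\ref{lemma:size} and $\Lambda\leq N$, its expectation is at most $48dr/K^{13}\leq0.001$.

Let $q\in G$ not be exceptional. Since $\log\psi(I)$ is an integer, an item $I$ dominates at most $\log\psi(I)$ of the $d$ candidates containing $q$. By the third property, the items of $A(q)$ together dominate at most $47k\hit(q)$ of them. With~\eqref{eq:hit} we obtain
\begin{equation}\label{eq:dominated}
\Pr[q\in G\text{ and some item of }A(q)\text{ dominates }y]\leq0.048.
\end{equation}

\paragraph{A typical candidate.}
Let $H_y$ be the set of $q'\in y\cap G$ such that $a(q')=0$ and no item of $A(q')$ dominates $y$. The measure $\nu=\mu_{H_y}$ satisfies the assumption of Lemma~\ref{lemma:moment} with $\theta=1/N$. For single items this holds by the definition of $H_y$, and for larger sets by the fourth property of Lemma~\ref{lemma:main} and $S\geq N$. So, over the last sample, $N\hat\nu$ has mean $N\mu(H_y)\leq1$ and variance at most $2r/K$. As $\alpha(y)\geq\min(1,N\hat\nu)$, we get
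$$\E\alpha(y)\geq\Pr[q\in H_y]-\sqrt{2r/K}.$$
Some bridge applies to $q$ with probability at most $\pi w^2=1/w$, so the truncated algorithm outputs $0$ with probability at least $2/3-1/w-0.01$. Subtracting~\eqref{eq:bad} and~\eqref{eq:dominated} gives
\begin{equation}\label{eq:absent}
\E\alpha(y)\geq0.6.
\end{equation}

\paragraph{An inserted candidate.}
Given $y\in X$, a second bridge applies to $q$ with probability at most $1/w$. So the truncated algorithm outputs $0$ with conditional probability at most $1/3+1/w$. Since $Z$ has mean $1$ over the last sample, \eqref{eq:bad} gives
\begin{equation}\label{eq:present}
\E[\alpha(y)\mid y\in X]\leq\Pr[a(q)=0\mid y\in X]\leq\frac13+\frac1w+\frac{w^{-17}}\pi\leq0.35.
\end{equation}

\paragraph{The contradiction.}
For each fixed candidate $y$, let $\xi_y$ be the indicator of $y\in X$, and let the receiver draw a bit $\zeta_y$ which is $1$ with probability $\alpha(y)$. Put $\delta_y=\Pr[\zeta_y=1]-\Pr[\zeta_y=1\mid\xi_y=1]$. All candidates are in $X$ with the same probability, so by~\eqref{eq:absent} and~\eqref{eq:present} the average of $\delta_y$ is at least $1/4$. The mutual information $\mathbf I(\xi_y;\zeta_y)$ is at least $\pi$ times the divergence of the law of $\zeta_y$ given $\xi_y=1$ from its unconditional law. By Pinsker's inequality it is thus at least $2\pi\delta_y^2$. The bits $\xi_y$ are independent, so by convexity
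$$\mathbf I\big(X;(\zeta_y)_y\big)\geq\sum_y\mathbf I(\xi_y;\zeta_y)\geq\frac{\pi dN}8\geq\frac N{8w^3}.$$
But the bits $\zeta_y$ are computed from a prefix-free message and from data independent of $X$. Hence the left side is at most the expected length of the message, which contradicts~\eqref{eq:length}.
\qed
\end{proof}

Summing over the epochs gives $t_q\geq L^2/400-L\geq L^2/800$, which proves the main result.

\begin{theorem}\label{theorem:lower}
Consider a cell probe structure for dynamic dispatching on trees with $n$ vertices and at most $n$ bridges, which answers each query correctly with probability at least $2/3$. If it has cell size $w\geq\log n$, amortized expected update time $t_u$ and expected query time $t_q$, then
$$t_q=\Omega\left(\left(\frac{\log n}{\log(wt_u)}\right)^2\right).$$
This holds regardless of the space used, and even if a query only has to distinguish no applicable bridge from exactly one. If $t_u$ bounds the expected cost of every single update, it also holds without deletions.
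\end{theorem}

In \emph{rectangle stabbing emptiness} we maintain a set of axis-parallel rectangles, and a query asks whether some rectangle contains a given point. In \emph{range parity} we insert points, and a query $(x,y)$ asks for the parity of the number of points $(x',y')$ with $x'\leq x$ and $y'\leq y$. In \emph{range counting} it asks for the number itself.

\begin{corollary}
On the $n\times n$ grid, Theorem~\ref{theorem:lower} holds for rectangle stabbing emptiness. Its bound also holds for range parity and range counting, with at most $n$ insertions, no deletions and amortized update time.
\end{corollary}

\begin{proof}
Number the vertices of depth $d_L$ from left to right. Every candidate becomes a rectangle $[x_1,x_2)\times[y_1,y_2)$ with coordinates at most $\sqrt n$, which gives the first claim. For the second, simulate both the insertion and the deletion of a rectangle by inserting its four corners. A query counts an odd number of these corners exactly when it lies in the rectangle, so range parity returns the parity of the number of applicable bridges.

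The sequence of Lemma~\ref{lemma:updates} produces $\Oh(\sqrt n\log^2n)$ points. To make them distinct, expand every grid position into a square of side $\lceil n^{1/3}\rceil$, put the $s$-th inserted point at the $s$-th position of its square, and ask queries at the upper right corners of the squares. Maintaining $s$ adds $\Oh(1)$ probes per update.
\qed
\end{proof}

\section{Conclusions}

With logarithmic word size, allowing polylogarithmic-time updates changes the optimal query time of binary dispatching from $\frac{\log n}{\log\log n}$ to its square, and linear space still suffices. We leave three questions open:

\begin{enumerate}
\item what is the optimal query time when updates take $o(\log^2n/\log\log n)$ time? Theorem~\ref{theorem:lower} applies, but we do not know whether it is tight there.
\item can the trade-off of Theorem~\ref{theorem:tradeoff} be achieved in linear space?
\item do methods with $d\geq3$ arguments need $\Omega((\frac{\log n}{\log\log n})^d)$ query time, matching the structure of~\cite{Nekrich}?
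\end{enumerate}

\end{document}
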